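# Extremal exponents, the residual spectrum, and limit multiplicities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the residual spectrum of any arithmetic locally symmetric space of dimension $d$ has $O(t^{d-2})$ Laplace eigenvalues up to $t^2$. We deduce Sarnak's conjecture on the Weyl law for congruence subgroups. We also prove the limit multiplicity property for the principal congruence subgroups of every semisimple group over a number field. No information about automorphic $L$-functions is used.

## 1. Introduction

Let $\mathbf G$ be a connected semisimple group over $\mathbb Q$. Put $G=\mathbf G(\mathbb R)$, let $K$ be a maximal compact subgroup, and put $X=G/K$ and $d=\dim X$. Let $\Gamma\subset\mathbf G(\mathbb Q)$ be arithmetic and let $\tau$ be a $K$-type. For $*\in\{\mathrm{disc},\mathrm{cusp},\mathrm{res}\}$, let $N_*(t)$ count the eigenvalues $\le t^2$ of the Bochner Laplacian on $\mathrm{Hom}_K(\tau,L^2_*(\Gamma\backslash G))$.

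Sarnak conjectured that, for congruence subgroups, $N_{\rm cusp}$ obeys Weyl's law and $N_{\rm res}$ has lower order ([Sa]; see [M2, Conjecture 1.1]). The bound $N_{\rm res}(t)=O(t^{d-1})$ is expected for all arithmetic groups [M2, §1].

### Previous results

- Donnelly [Do] proved the Weyl upper bound for $N_{\rm cusp}$. Lindenstrauss and Venkatesh [LV] proved the spherical cuspidal Weyl law, stated for split adjoint groups, and Maiti [Ma] extended it to all $K$-types.
- Müller [M1] proved $N_{\rm res}(t)=O(t^{4d})$. Ji [Ji] proved the Weyl upper bound for $N_{\rm disc}$ under restrictions on the group.
- Müller [M2] proved Sarnak's conjecture, with $N_{\rm res}(t)=O(t^{d-1})$, under a hypothesis on automorphic $L$-functions. It is known for inner forms of $GL_n$, quasi-split classical groups and $G_2$. Under a hypothesis of the same kind, Finis and Matz [FM] obtained $O(t^{d-2})$ in the spherical case. Finis and Lapid [FL1, §1.3] record the general residual bound as open.
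- Limit multiplicities are known for cocompact towers [DW, De], for more general cocompact families [ABB], and for discrete series [Sav]. For non-uniform lattices and the whole unitary dual, Finis, Lapid and Müller [FLM] treated principal congruence subgroups of $GL_n$ and $SL_n$. They reduced the general case to two conjectures on intertwining operators, (TWN) and (BD). Finis and Lapid [FL2, FL3] treated inner forms of these groups, quasi-split classical groups and certain groups of rank two, allowing non-principal levels.

### New results

**Theorem A.** For every $\mathbf G$, every arithmetic $\Gamma$ (congruence or not) and every $\tau$,
$$N_{\rm res}(t)=O(t^{d-2}).$$

Thus the Weyl upper bound holds for the whole discrete spectrum. The exponent is optimal in this generality: on $SL_2\times\mathbf G_1$, take constants tensored with cusp forms.

**Theorem B.** Suppose that no $\mathbb Q$-simple factor of $\mathbf G$ is compact over $\mathbb R$, and let $\Gamma$ be a torsion-free congruence subgroup. Then
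$$N_{\rm disc}(t)\sim N_{\rm cusp}(t)\sim C_Wt^d,\qquad C_W=\frac{\dim\tau\cdot\mathrm{vol}(\Gamma\backslash X)}{(4\pi)^{d/2}\,(d/2)!}.$$

Now let $\mathbf G'$ be a connected semisimple group over a number field $F$. Let $S$ be a finite set of places containing the infinite ones. As in [FLM], fix a good maximal compact subgroup $\mathbf K=\prod\mathbf K_v$ of $\mathbf G'(\mathbb A_F)$. For ideals $\mathfrak n$ prime to $S$, let $\mathbf K^S(\mathfrak n)\subset\mathbf K^S$ be the principal congruence subgroup.

**Theorem C.** For every bi-$\mathbf K_S$-finite $h\in C_c^\infty(\mathbf G'(F_S))$,
$$\lim_{N\mathfrak n\to\infty}\operatorname{tr}R_{\rm disc}(h\otimes 1_{\mathbf K^S(\mathfrak n)})=\mathrm{vol}(\mathbf G'(F)\backslash\mathbf G'(\mathbb A_F))\,h(1).$$
The same holds for $R_{\rm cusp}$.

By Sauvageot's density principle ([Sau], completed in [Ta]; see [FLM, §2]), Theorem C gives the limit multiplicity property. That is, the normalized discrete spectral measures converge to Plancherel measure on Jordan measurable tempered sets, and to zero on bounded non-tempered sets. We do not treat non-principal levels.

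### Method

One ingredient comes from the work of Chan and Huang [CH] on discrete series of graded Hecke algebras. They choose a weight minimizing the normalized pairing $-\langle\operatorname{Re}\nu,\varpi\rangle/|\varpi|$ with the fundamental weights. Minimality forces a discrete series on a maximal Levi subalgebra, which gives their "minimally induced module". They also sort weights by sign patterns.

We apply the first device to the exponents of automorphic forms. The minimal exponent locates the residual spectrum (§3). Sign patterns, which resemble theirs, let us count square-integrable forms even when their mass lies arbitrarily far out in the cusps (§4).

This count is the main new step. It can be viewed as a higher-rank form of the outgoing condition of Lax and Phillips [LP], combined with a determinant argument in the spirit of [CM]. Section 6 adapts the relation between spectral parameters at different places used in [LV].

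## 2. Preliminaries

From now on $\tau$ may be a finite set of $K$-types. Implied constants may depend on $\tau$ and on a fixed arithmetic group $\Gamma_0$.

### 2.1. Multipliers

Give $X$ the Killing metric and put $|g|=\mathrm{dist}(K,gK)$. We may assume that the Cartan involution $\vartheta$ preserves a maximal $\mathbb Q$-split torus, with Lie algebra $\mathfrak a_0$ of dimension $r$. Let $\mathfrak t\oplus\mathfrak a$ be a maximally split $\vartheta$-stable Cartan subalgebra, with split part $\mathfrak a\supset\mathfrak a_0$. Identify the Euclidean space $\mathfrak h=i\mathfrak t\oplus\mathfrak a$ with its dual, and let $W$ be the complex Weyl group.

Infinitesimal characters are elements $\lambda\in\mathfrak h_{\mathbb C}/W$. There is a constant $R_0$ such that every irreducible unitary representation containing a type in $\tau$ satisfies
$$|\operatorname{Re}\lambda|\le R_0,\qquad \operatorname{Im}\lambda\in W\mathfrak a,\qquad \vartheta\bar\lambda\in W\lambda. \tag{2.1}$$
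These are standard consequences of the Langlands classification. The Laplace eigenvalue is $|\operatorname{Im}\lambda|^2+O(1)$.

Let $\gamma$ be a finite $W$-invariant measure on $\mathfrak h$ supported in $|y|\le s$. Put $\hat\gamma(\lambda)=\int e^{\langle\lambda,y\rangle}d\gamma(y)$. On a unitary representation, let $A_\gamma$ act by the *symbol* $\hat\gamma(\lambda)$ on the $\tau$-part, and by zero on the other $K$-types. Then $\|A_\gamma\|\le e^{R_0s}\|\gamma\|$.

We use Arthur's multiplier theorem ([A1]; [A2, Theorem 20.4]). If $f\in C_c^\infty(G)$ is bi-$K$-finite and supported in $|g|\le s'$, it provides $f_\gamma$, supported in $|g|\le s+s'$, with $\pi(f_\gamma)=\hat\gamma(\lambda_\pi)\pi(f)$.

Applying this to an approximate identity shows that $A_\gamma$ enlarges supports in $\Gamma\backslash X$ by at most $s$. If $\gamma$ is smooth, the functions $f_\gamma$ converge in all Sobolev norms by the Plancherel theorem. In that case $A_\gamma=R(k_\gamma)$, with $k_\gamma$ smooth and supported in $|g|\le s$.

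Fix a smooth $\gamma_0\ge0$ on $\mathfrak h$ with sufficiently small support, with integral $2$, and with $\hat\gamma_0\ge0$ on $i\mathfrak h$. For $\mu\in\mathfrak a$ and $s\ge1$, let $A_{\mu,s}=R(k_{\mu,s})$ have symbol
$$\sum_{w\in W}\hat\gamma_0\big((w\lambda-i\mu)/s\big).$$
The function $k_{\mu,s}$ is supported in $|g|\le1/s$. Put $D=\mathrm{dist}(\operatorname{Im}\lambda,W\mu)$. Under (2.1), the symbol has modulus at least $1$ when $D\le s$, and it is $O_N((1+D/s)^{-N})$ for every $N$. Write $A_\mu=A_{\mu,1}$.

By Harish-Chandra's Plancherel formula [HC], finitely many tempered series meet $\tau$. Each is parametrized by a subspace of $\mathfrak a$, with density $O(\prod_{\beta>0}(1+|\langle\beta,\cdot\rangle|))$. Here $\beta$ runs over the $d-\dim\mathfrak a$ positive roots of $\mathfrak a$, counted with multiplicity. Hence
$$\|k_{\mu,s}\|_2^2\ll s^{\dim\mathfrak a}\prod_{\beta>0}(s+|\langle\beta,\mu\rangle|). \tag{2.2}$$

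### 2.2. Siegel sets and weights

Fix a minimal rational parabolic subgroup $U_0M_0\exp\mathfrak a_0$. Let $\Delta$ be its simple roots and $(\varpi_\alpha)$ the dual basis of $\mathfrak a_0$. For a standard parabolic subgroup $P=U_PM_P\exp\mathfrak a_P$, put $\Delta_P=\{\alpha:\varpi_\alpha\in\mathfrak a_P\}$. Let $\mathfrak a_P^+$ be the closed cone spanned by these $\varpi_\alpha$. Write $P_\alpha$ for the maximal parabolic subgroup with $\Delta_P=\{\alpha\}$.

Write $x=ume^{H(x)}k$. A Siegel set $\mathfrak S$ is defined by requiring $m$ to lie in a compact set and $\alpha(H(x))\ge-c_0$ for all $\alpha\in\Delta$. We leave $u\in U_0$ unrestricted. By reduction theory [Bo], $G=\Gamma_0\mathcal C_0\mathfrak S$ for some $\mathfrak S$ and some finite $\mathcal C_0\subset\mathbf G(\mathbb Q)$.

Let $\Gamma\subset\Gamma_0$ have index $n$, and put $\Gamma_g=g^{-1}\Gamma g\cap U_0$. Let $\mathcal C$ consist of representatives of the double cosets $\Gamma\backslash\Gamma_0g/(g^{-1}\Gamma_0g\cap U_0)$, for $g\in\mathcal C_0$. The Siegel finiteness property for $\Gamma_0$ gives, uniformly in $\Gamma$,
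$$\int_{\Gamma\backslash G}|\phi|^2\asymp\sum_{g\in\mathcal C}\int_{\Gamma_g\backslash\mathfrak S}|\phi(gx)|^2dx.$$

Define the height $\ell(x)=\min_{\delta\in\Gamma_0}|\delta x|$. It is $1$-Lipschitz, and
$$\ell(gx)=|H(x)|+O(1)\qquad(g\in\mathcal C,\ x\in\mathfrak S).$$
The upper bound is clear. For the lower bound, each $\langle\varpi_\alpha,H(\cdot)\rangle$ is bounded above on $\mathcal C_0^{-1}\Gamma_0$, because $\Gamma_0$ preserves a lattice in the corresponding highest weight representation. Also $H$ is $1$-Lipschitz. Now pair with the direction of a dominant vector at bounded distance from $H(x)$.

Let $1_T$ be the indicator function of $\{\ell\le T\}$. For fixed $\kappa\ge0$ and variable $T$, put
$$b=e^{-\kappa(\ell-T)_+},\qquad \|\phi\|_b=\|b\phi\|_2 .$$
Say that an operator has *reach* $\le s$ if it moves supports by at most $s$ in height. For such an operator $A$,
$$\|A\phi\|_b\ll_\kappa(1+s)e^{\kappa s}\|A\|\,\|\phi\|_b. \tag{2.3}$$
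Indeed, with respect to the shells $m\le\ell<m+1$, the operator $A$ has $O(1+s)$ nonzero block diagonals, each of norm at most $\|A\|$.

For $g\in\mathbf G(\mathbb Q)$ put $\phi^g(x)=\phi(gx)$, and let $\phi^g_P$ be its constant term along $P$. For a family $\psi=(\psi^g)$ and a set $\mathcal R\subset\mathfrak S$ defined by conditions on $H(x)$, put
$$\|\psi\|_{\mathcal R}^2=\sum_{g\in\mathcal C}\int_{\Gamma_g\backslash\mathcal R}|\psi^g(x)|^2e^{-2\kappa(|H(x)|-T)_+}dx.$$
Then $\|\phi_P\|_{\mathfrak S}\le\|\phi\|_{\mathfrak S}\asymp\|\phi\|_b$.

Let $\mathfrak S_P(D)$ be the part of $\mathfrak S$ where $\alpha(H(x))\ge D$ holds exactly for $\alpha\in\Delta_P$. Let $\nabla\phi$ be the vector of right derivatives along a basis of $\operatorname{Lie}G$.

**Lemma 2.1.** $\|\phi-\phi_P\|_{\mathfrak S_P(D)}\ll_\kappa ne^{-D}\|\nabla\phi\|_b$.

*Proof.* Fix $y=me^Hk$ and consider $u\mapsto\phi^g(uy)$ on $\Gamma_g\backslash U_0$. The constant term is the average over right $U_P$-orbits. These orbits are connected covers, of degree at most $n$, of members of a fixed compact family of closed manifolds. Their Poincaré constants are therefore $O(n)$. A right derivative along $Y\in\operatorname{Lie}U_P$ is a derivative of $\phi$ along $\mathrm{Ad}(y^{-1})Y$, which has size $O(e^{-D}|Y|)$. Integrate over $y$. ∎

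**Lemma 2.2.** Suppose that $\Gamma$ is normal in $\Gamma_0$ and that $k$ is supported in $|g|\le\varepsilon\le\varepsilon_0$. For any interval $I$,
$$\|1_{\ell\in I}R(k)\|_{HS}^2\ll_{\varepsilon_0} n\|k\|_2^2\sum_{g\in\mathcal C_0}\int \#\{u\in\Gamma_g:|\mathrm{Ad}(e^{-H})\log u|\le C\varepsilon\}\,e^{-2\rho(H)}dH.$$
The integral is over $H$ with all $\alpha(H)\ge-c_0$ and $\mathrm{dist}(|H|,I)\le C$, where $C=C(\varepsilon_0)$.

*Proof.* The kernel of $R(k)R(k)^*$ at $(x,x)$ is at most $\|k\|_2^2$ times the number of $\delta\in\Gamma$ with $|x^{-1}\delta x|\le2\varepsilon$. This number is $\Gamma_0$-invariant. So it suffices to bound it at points $gx$, where $g\in\mathcal C_0$ and $x\in\mathfrak S$ has bounded $U_0$-component.

By the Siegel property for a larger Siegel set, the relevant elements of $g^{-1}\Gamma g$ lie in boundedly many cosets $U_0\delta$. Two in the same coset differ by some $u\in\Gamma_g$ with $|x^{-1}ux|\le4\varepsilon$. Since $e^{-H(x)}x$ stays in a compact set, this gives $|\mathrm{Ad}(e^{-H(x)})\log u|\ll\varepsilon$. ∎

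## 3. The minimal exponent

An *eigenform* is a nonzero element of the $\tau$-part of $L^2(\Gamma\backslash G)$ with an infinitesimal character $\lambda$. It is an automorphic form.

For $H\in\mathfrak a_P$ put $L_H\psi(x)=e^{-\rho_P(H)}\psi(e^Hx)$. This is an isometry on the left $U_P$-invariant functions in $L^2(\Gamma_g\backslash G)$. We use two standard facts ([La, §§4–5]; [MW, I.3 and I.4.11]).

**(E1)** Each $\phi_P^g$ is a finite sum of generalized eigenfunctions of the $L_H$. Their *exponents* have the form $\nu(H)=\langle\lambda,wH\rangle$ with $w\in W$. The $\nu$-component is killed by $(L_H-e^{\nu(H)})^{|W|}$.

**(E2)** An automorphic form is square-integrable if and only if $\operatorname{Re}\nu(\varpi_\alpha)<0$ for every $P$, every exponent $\nu$ of every $\phi_P^g$, and every $\alpha\in\Delta_P$. The same criterion holds on $M_P$.

The following is the automorphic form of minimal induction in [CH].

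**Proposition 3.1.** Let $\phi$ be a non-cuspidal eigenform. There exist $\alpha\in\Delta$, a real number $s>0$, and a nonzero square-integrable automorphic form on $M_{P_\alpha}$ with infinitesimal character $\lambda_M$, such that
$$\lambda\in W\big(\lambda_M-s\varpi_\alpha/|\varpi_\alpha|\big).$$
Moreover $\operatorname{Im}\lambda\in W\mathcal Z$, where
$$\mathcal Z=\bigcup_{\alpha\in\Delta}\ \bigcup_{\beta\text{ root of }\mathfrak a}\ \mathfrak a\cap\varpi_\alpha^\perp\cap\beta^\perp .$$

*Proof.* Put $e_\alpha=\varpi_\alpha/|\varpi_\alpha|$. Among all $\alpha$, all $g$ and all exponents $\nu$ of $\phi^g_{P_\alpha}$, choose one minimizing $m=-\operatorname{Re}\nu(e_\alpha)$. Only finitely many values occur, and $m>0$. Put $M=M_{P_\alpha}$.

The leading polynomial coefficient of the $\nu$-component, evaluated at a suitable element of $K$, is a nonzero automorphic form $\psi$ on $M$. Let $\nu'$ be an exponent of a rational translate of $\psi$ along $Q\cap M$, where $Q\subset P_\alpha$ is standard. By transitivity of constant terms, $\nu+\nu'$ is an exponent of a rational translate of $\phi$ along $Q$. For $\alpha'\in\Delta_Q\setminus\{\alpha\}$, it restricts to an exponent along $P_{\alpha'}$. Minimality gives
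$$-\operatorname{Re}\nu'\big(e_{\alpha'}-\langle e_{\alpha'},e_\alpha\rangle e_\alpha\big)\ge m\big(1-\langle e_{\alpha'},e_\alpha\rangle\big)>0.$$
The vectors on the left are positive multiples of the fundamental coweights of $M$. By (E2), $\psi$ is square-integrable.

Replace $\psi$ by a nonzero component with an infinitesimal character $\lambda_M$, represented so that $\mu=\operatorname{Im}\lambda_M\in\mathfrak a\cap e_\alpha^\perp$. By the Harish-Chandra homomorphism we may take $\lambda=\lambda_M-se_\alpha$, with $\operatorname{Re}s=m$. Both $\langle\lambda,\lambda\rangle$ and $\langle\lambda_M,\lambda_M\rangle$ are real by unitarity. Hence $s^2$ is real, and so $s=m$.

Apply the last relation of (2.1) to $G$ and to $M$. It gives $w\in W$ with
$$w(\lambda_M-se_\alpha)=\lambda_M+se_\alpha.$$
Thus $w$ fixes $\mu$ but not $e_\alpha$. The stabilizer of $\mu$ is generated by root reflections, so some root is orthogonal to $\mu$ but not to $e_\alpha$. Its restriction to $\mathfrak a$ is the required $\beta$. ∎

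## 4. Counting square-integrable forms

**Theorem 4.1.** There are constants $\kappa$ and $C$, depending only on $\Gamma_0$ and $\tau$, with the following property. Let $[\Gamma_0:\Gamma]=n$, let $\mu\in\mathfrak a$, and let $T\ge C\log(n(2+|\mu|))$. Let $V$ be spanned by finitely many eigenforms with $\mathrm{dist}(\operatorname{Im}\lambda,W\mu)\le1$. If $(\phi_i)$ is an orthonormal basis of $V$ for $\|\cdot\|_b$, then
$$\dim V\le C\sum_i\|1_{2T}A_\mu\phi_i\|_b^2 .$$

We use this in the following form. Suppose that an integral operator $A$ of reach $\le s$ agrees with $A_\mu$ on $V$. The functions $b\phi_i$ are orthonormal in $L^2$, so the sum is at most $\|b1_{2T}Ab^{-1}\|_{HS}^2$. Hence, for any $L\le T-s$,
$$\dim V\le C\big(\|1_LA\|_{HS}^2+e^{2\kappa s}\|(1_{2T}-1_L)A\|_{HS}^2\big). \tag{4.1}$$

The proof needs a lemma from linear algebra.

**Lemma 4.2.** Let $V_j\neq0$ be finite-dimensional Hilbert spaces, with subspaces $V_j'$ of codimension $o(\dim V_j)$. Let $B_1,\dots,B_m$ be commuting operators on each $V_j$, bounded uniformly in $j$, with $|\det B_1|\ge1$. Then, along a subsequence, there are unit vectors $\phi_j\in V_j'$ and scalars $z_i$ such that $|z_1|\ge1$ and $\|(B_i-z_i)\phi_j\|\to0$ for all $i$.

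*Proof.* Let $V_j^{(k)}$ consist of the vectors sent into $V_j'$ by every monomial of degree $\le k$ in the $B_i$. Choose $k_j\to\infty$ so slowly that $V_j^{(k_j)}$ has codimension $o(\dim V_j)$. For fixed $l$, Hadamard's inequality and $|\det B_1^l|\ge1$ give
$$\liminf_j\big\|B_1^l|_{V_j^{(k_j)}}\big\|\ge1.$$

Form a Hilbert ultraproduct of the $V_j$. Inside it, let $\mathcal V$ be the intersection over $k$ of the ultraproducts of the $V_j^{(k)}$. This closed subspace is invariant under every $B_i$, and $\|B_1^l|_{\mathcal V}\|\ge1$ for all $l$. So $B_1|_{\mathcal V}$ has spectral radius at least $1$, and therefore an approximate eigenvalue $z_1$ with $|z_1|\ge1$.

For commuting Hilbert space operators, an approximate eigenvalue of one extends to a joint approximate eigenvalue [Bu]. A diagonal choice gives the $\phi_j$. ∎

### Proof of Theorem 4.1

**Step 0: sign patterns.** Represent each infinitesimal character by some $\lambda$ with $\operatorname{Re}\lambda$ in a fixed closed chamber of $\mathfrak h$. Its *sign pattern* is
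$$\Sigma=\Big\{v\in\bigcup_{\alpha\in\Delta}W\varpi_\alpha:\ \langle\operatorname{Re}\lambda,v\rangle<0\Big\}.$$
There are finitely many patterns. Let $\Lambda\subset\mathfrak h$ be a $W$-stable lattice containing the $\varpi_\alpha$.

For each pattern choose a nonzero $a\in\Lambda$ in the chamber with $\langle a,v\rangle<0$ for all $v\in\Sigma$. This is possible because these conditions are open and are satisfied by $\operatorname{Re}\lambda$. Since both vectors lie in the chamber, $\langle\operatorname{Re}\lambda,a\rangle\ge0$.

There is $c\in(0,1)$ such that, for every pattern, $\langle a,v\rangle\le-c|a||v|$ on the convex cone spanned by $\Sigma$. Define
$$3\eta=1-\sqrt{1-c^2},\qquad \kappa=(R_0+1)/\eta.$$
For $\xi\in\mathfrak h$ and $v$ in that cone, we then have
$$|\xi|\le\kappa+R_0,\quad\langle\xi,a\rangle\ge-|a|\quad\Longrightarrow\quad\langle\xi,v\rangle\le(1-2\eta)\kappa|v|. \tag{4.2}$$
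To see this, normalize $a$ and $v$ to be unit vectors. Then $|v+ca|^2\le1-c^2$, so $\langle\xi,v\rangle\le(\kappa+R_0)(1-3\eta)+1\le(1-2\eta)\kappa$.

By (2.3), the $A_\mu$ are bounded for $\|\cdot\|_b$ by a uniform constant $C_1\ge1$. Replace each $a$ by a multiple so that $|a|\ge\log C_1$.

**Step 1: an approximate eigenvector.** Suppose the theorem fails with $C=j$ for every $j$. We usually omit $j$ from the notation. Then $T\ge j\log(n(2+|\mu|))$, and the sum in the theorem is $o(\dim V)$.

Split $V$ by sign pattern, keep the largest summand, and pass to a subsequence. We may thus assume that only one pattern $\Sigma$ occurs. By the singular value decomposition, there is $V'\subset V$ of codimension $o(\dim V)$ on which
$$\|1_{2T}A_\mu\phi\|_b\le o(1)\|\phi\|_b.$$

For $y\in\Lambda$, let $\theta_y$ act on the $\lambda$-eigenspace of $V$ by $e^{\langle\lambda,y\rangle}$. This defines an action of $\mathbb C[\Lambda]$ commuting with $A_\mu$. The invariants $\mathbb C[\Lambda]^W$ act by multipliers, each uniformly bounded for $\|\cdot\|_b$ by (2.3).

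Choose a finite set $Y\subset\Lambda$, containing $0$, that generates $\mathbb C[\Lambda]$ as a module over the invariants. Put
$$\|\phi\|_*^2=\sum_{y\in Y}\|\theta_y\phi\|_b^2 .$$
For this norm each fixed $\theta_y$ is uniformly bounded, and $\|A_\mu\|_*\le C_1$. All eigenvalues of $\theta_aA_\mu$ on $V$ have modulus at least $1$.

Apply Lemma 4.2 to $\theta_aA_\mu$, to $A_\mu$, and to $\theta_{\pm y}$ for $y$ in a basis of $\Lambda$. We obtain $\phi_j\in V'$, a character $\chi:\Lambda\to\mathbb C^\times$ and $z\in\mathbb C$ such that
$$\|(\theta_y-\chi(y))\phi_j\|_b\to0\quad(y\in\Lambda),\qquad\|(A_\mu-z)\phi_j\|_b\to0,\qquad|\chi(a)z|\ge1.$$
The first relation shows that $\|\phi_j\|_b$ has a positive limit, so we rescale to $\|\phi_j\|_b=1$. Since $z\ne0$,
$$\|1_{2T}\phi_j\|_b\to0. \tag{4.3}$$
Write $|\chi(y)|=e^{\langle\xi,y\rangle}$. From $|z|\le C_1$ we get $\langle\xi,a\rangle\ge-|a|$.

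**Step 2: finite propagation.** Apply (2.3) to the multiplier $\sum_w\theta_{mwy}$ and let $j\to\infty$. This gives
$$\Big|\sum_{w\in W}\chi(wy)^m\Big|\ll(1+m|y|)e^{(\kappa+R_0)m|y|}\qquad(m\ge1).$$
The generating series of these power sums has a pole at $\chi(y)^{-1}$. Hence $|\chi(y)|\le e^{(\kappa+R_0)|y|}$ for all $y\in\Lambda$, that is, $|\xi|\le\kappa+R_0$. So (4.2) applies to $\xi$.

**Step 3: reduction to constant terms.** Put $D=\sqrt j\log(n(2+|\mu|))$. Then $D\to\infty$ and $D=o(T)$.

The Casimir identity shows that $\nabla A_\mu$ has operator norm $O(2+|\mu|)$, and its reach is bounded. Apply Lemma 2.1 and (2.3) to $A_\mu\phi_j$. Since $\phi_j-z^{-1}A_\mu\phi_j\to0$, we get
$$\|\phi_j-(\phi_j)_P\|_{\mathfrak S_P(D)}\to0. \tag{4.4}$$

Consider $x\in\mathfrak S_P(D)$ with $|H(x)|\ge3T/2$. For large $j$ the group $P$ is proper, and $H(x)$ lies within $O(D)=o(|H(x)|)$ of $\mathfrak a_P^+$. These points are therefore covered by a fixed finite number of regions
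$$\mathcal R=\{x\in\mathfrak S_P(D):\ |H(x)|\ge3T/2,\ \ \langle H(x),H_0\rangle\ge(1-\eta)|H(x)||H_0|\},$$
where $0\ne H_0\in\Lambda\cap\mathfrak a_P^+$.

We claim that $\|(\phi_j)_P\|_{\mathcal R}\to0$ for each such region. Together with (4.3) and (4.4), this contradicts $\|\phi_j\|_b=1$.

**Step 4: proof of the claim.** Let $H$ be a fixed positive integer multiple of $H_0$. Let $W'$ consist of those $w$ with $w\varpi_\alpha\in\Sigma$ for all $\alpha\in\Delta_P$. Define $q_i\in\mathbb C[\Lambda]$ by
$$\prod_{w\in W'}(Z-\theta_{wH})^{|W|}=\sum_{i=0}^I q_i(\theta)Z^{I-i},\qquad I\le|W|^2 .$$
By (E1) and (E2), every exponent along $P$ of an eigenform in $V$ comes from some $w\in W'$. Consequently
$$\phi_P=-\sum_{i=1}^I L_H^{-i}\big(q_i(\theta)\phi\big)_P \tag{4.5}$$
for every eigenform in $V$. By linearity it holds for every $\phi\in V$. This is where square-integrability and the common sign pattern are used.

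For large $j$, if $x\in\mathcal R$ and $i\le I$, then $e^{-iH}x\in\mathfrak S$ and
$$T\le|H(x)-iH|\le|H(x)|-(1-\eta)i|H|+o(1).$$
Since $L_H$ is an isometry for the unweighted measure,
$$\|L_H^{-i}\psi_P\|_{\mathcal R}\ll e^{-(1-\eta)\kappa i|H|}\|\psi\|_b,$$
with a constant independent of $H$.

For $w\in W'$, the vector $wH$ lies in the cone spanned by $\Sigma$. So (4.2) gives
$$\lim_j\|q_i(\theta)\phi_j\|_b=|q_i(\chi)|\le2^Ie^{(1-2\eta)\kappa i|H|}.$$
Substituting both estimates into (4.5) yields
$$\limsup_j\|(\phi_j)_P\|_{\mathcal R}\ll e^{-\eta\kappa|H|}.$$
The region $\mathcal R$ does not depend on the multiple $H$. Letting $|H|\to\infty$ proves the claim and the theorem. ∎

## 5. Proof of Theorem A

We may pass to the simply connected cover and to a subgroup of finite index. On a product, the residual space is the sum of the tensor products of discrete spaces with at least one residual factor. Since $N_{\rm cusp}(t)\ll t^d$ by [Do], it suffices to treat an isotropic $\mathbb Q$-simple group. Take $\Gamma=\Gamma_0$.

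Let $\mathcal Z_t=\{\mu\in\mathcal Z:|\mu|\le2t\}$, and let $\mathcal N_s$ be a maximal $s$-separated subset of it. Proposition 3.1 and (4.1), with $T=C\log(2+2t)$, give for large $t$
$$N_{\rm res}(t)\ll\sum_{\mu\in\mathcal N_1}\|1_{2T}A_\mu\|_{HS}^2. \tag{5.1}$$

Suppose first that some $U_{P_\alpha}$ has dimension at most $2$. Then $\mathbf G$ is $SL_2$ or $SL_3$ over $\mathbb Q$, or $SL_2$ over a quadratic field. In each case either $\dim\mathfrak a=1$, or $\dim\mathfrak a=2$ and no $\varpi_\alpha$ is proportional to a root. Thus $\mathcal Z=\{0\}$, and (4.1) with $\mu=0$ gives $N_{\rm res}(t)=O(1)$.

Now suppose that $\dim U_{P_\alpha}\ge3$ for all $\alpha$. The set $\mathcal Z$ lies in root hyperplanes. Hence $|\mathcal N_s|\ll(1+t/s)^{\dim\mathfrak a-1}$, and at least one factor of the product in (2.2) is $O(s)$. This gives
$$\sum_{\mu\in\mathcal N_s}\|k_{\mu,2s}\|_2^2\ll s^2(s+t)^{d-2}\qquad(s\ge1). \tag{5.2}$$

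For every $s\ge1$ we have the inequality of positive operators
$$\sum_{\mu\in\mathcal N_1}A_\mu A_\mu^*\ll\sum_{j\ge0}2^{-j(d+1)}\sum_{\mu\in\mathcal N_{2^js}}A_{\mu,2^{j+1}s}A_{\mu,2^{j+1}s}^* . \tag{5.3}$$
Indeed, put $D=\mathrm{dist}(\operatorname{Im}\lambda,W\mathcal Z_t)$. The symbol on the left is $O((1+D)^{-d-1})$. The symbol of the $j$-th inner sum on the right is at least $1$ when $2^js\ge D$.

Consider a shell $m\le\ell<m+1$ with $m\le2T$. When $|H|=m+O(1)$, some simple root satisfies $\alpha(H)\ge c_1m-O(1)$. Take $s=e^{c_2m}$, with $0<c_2\le c_1$ so small that $s\le t$ on all these shells.

All kernels on the right of (5.3) are supported in $|g|\le1/s$. The set $\log\Gamma_g$ lies in a lattice adapted to the root spaces. So the integral in Lemma 2.2 is
$$\ll\int\prod_\beta\big(e^{-\beta(H)}+s^{-1}\big)\,dH\ll(1+m)^rs^{-3},$$
where $\beta$ runs over the roots in $U_0$ with multiplicity. Here the factors belonging to $U_{P_\alpha}$ are $O(s^{-1})$, and the others are bounded.

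By (5.2) and (5.3), this shell contributes $O((1+m)^re^{-c_2m}t^{d-2})$ to (5.1). Summing over $m$ proves Theorem A. ∎

## 6. Isolating the non-cuspidal spectrum

Put $\mathbf G=\mathrm{Res}_{F/\mathbb Q}\mathbf G'$ and normalize $\mathrm{vol}(\mathbf K_v)=1$ for $v\notin S$. Fix an open normal subgroup $J$ of $\prod_{v\in S,\,v<\infty}\mathbf K_v$, with idempotent $e_J$. Put
$$Y_{\mathfrak n}=\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A)/J\mathbf K^S(\mathfrak n),\qquad\mathcal G=\mathbf K^S/\mathbf K^S(\mathfrak n),\qquad n=|\mathcal G|.$$

The space $Y_1$ is a finite union of arithmetic quotients $\Gamma_0\backslash G$. Over each of them, $Y_{\mathfrak n}$ is a union of normal covers of total degree $n$. We pull the height back from $Y_1$. A fixed Hecke operator has bounded reach, and $\mathcal G$ preserves the height.

Summing Theorem 4.1 over these covers shows that (4.1) holds on $Y_{\mathfrak n}$ whenever $V$ is the direct sum of its restrictions to them.

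Let $p$ be a rational prime, prime to $S$ and $\mathfrak n$, such that $\mathbf G$ splits over $\mathbb Q_p$ and $\mathbf K_p$ is hyperspecial. Infinitely many such primes exist. For each $\alpha\in\Delta$ choose a cocharacter $y_\alpha$, a positive multiple of $\varpi_\alpha$, such that $z_\alpha=y_\alpha(p)$ lies in $J$ at the finite places of $S$.

Let $\mathcal P_\alpha$ and $\mathcal U_\alpha$ be the images in $\mathcal G$ of $P_\alpha\cap\mathbf K^S$ and $U_{P_\alpha}\cap\mathbf K^S$. Then $z_\alpha$ defines a central element of $\mathcal P_\alpha/\mathcal U_\alpha$. For an irreducible representation $\sigma$ of $\mathcal G$, put
$$Z(\sigma)=\{(\alpha,\zeta):\ \zeta\text{ is an eigenvalue of }z_\alpha\text{ on }\sigma^{\mathcal U_\alpha}\}.$$
We regard a Satake parameter $u$ at $p$ as a character of the cocharacter lattice. We write $du$ for the spherical Plancherel measure.

**Lemma 6.1.** Fix $p$, $B\ge0$ and $\varepsilon>0$. For each $\mathfrak n$ prime to $p$ there is an operator $E$ on the $\tau$-part of $L^2(Y_{\mathfrak n})$ with these properties.

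1. On the $\sigma$-isotypic part, $E$ is a finite sum of products of multipliers and spherical Hecke operators at $p$. Their supports are bounded independently of $\mathfrak n$ and $\sigma$. The symbol $\Phi_\sigma(\lambda,u)$ lies in $[0,1]$ on unitary representations.
2. $E$ is the identity on the orthogonal complement of the cusp forms.
3. If $|Z(\sigma)|\le B$, then $\int\Phi_\sigma(\lambda,u)\,du\le\varepsilon$ for every $\lambda$ satisfying (2.1).

For $B=0$ no prime $p$ is needed.

*Proof.* For $|\zeta|=1$ put
$$\aleph_{\alpha,\zeta}=C^{-1}\prod_{v,v'\in Wy_\alpha}\big(1-\zeta\,p^{\langle\lambda,v\rangle}u(v')\big),\qquad \Psi_{\alpha,\zeta}=(1-|\aleph_{\alpha,\zeta}|^2)^k .$$
Here $C$ is chosen so that $|\aleph|\le1$ whenever $|\operatorname{Re}\lambda|\le R_0$ and $u$ is the parameter of a unitary representation. The function $\aleph$ is $W$-invariant in each variable separately. It is therefore the symbol of an operator of the stated kind, and so is its complex conjugate, by taking the adjoint.

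The numbers $\zeta p^{\langle\lambda,v\rangle}$ range over a compact set. For each value of them, $\aleph$ is a nonzero Laurent polynomial in $u$. The measure $du$ is absolutely continuous on the compact torus. Dini's theorem now shows that $\int\Psi_{\alpha,\zeta}\,du\to0$ uniformly as $k\to\infty$. Take $k$ large and put
$$\Phi_\sigma=1-\prod_{(\alpha,\zeta)\in Z(\sigma)}(1-\Psi_{\alpha,\zeta})\quad\text{if }|Z(\sigma)|\le B,\qquad\Phi_\sigma=1\quad\text{otherwise}.$$
This gives (1) and (3).

For (2), use Langlands' spectral decomposition [La, MW]. The complement of the cusp forms is a direct integral of irreducible representations $\pi$. Each $\pi$ is a subquotient of $\mathrm{Ind}_Q^G\pi'$, where $Q$ is a proper standard parabolic subgroup and $\pi'$ is an irreducible automorphic representation of its Levi subgroup.

Choose $\alpha$ with $Q\subset P_\alpha$. The central character of $\pi'$ is trivial on the rational point $z_\alpha$. Suppose that $\pi$ contributes to the $\sigma$-part of $L^2(Y_{\mathfrak n})$. The local values of this central character on $z_\alpha$ are:

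- $p^{\langle\lambda,v\rangle}$ at infinity and $u(v')$ at $p$, for some $v,v'\in Wy_\alpha$;
- $1$ at the finite places of $S$, because $\pi$ has $J$-fixed vectors;
- an eigenvalue $\zeta$ of $z_\alpha$ on $\sigma^{\mathcal U_\alpha}$ at the remaining places taken together.

The last two statements follow from the Iwasawa decomposition and Frobenius reciprocity. The product of these values is $1$. So $\aleph_{\alpha,\zeta}(\pi)=0$ and $\Phi_\sigma(\pi)=1$.

For $B=0$, the operator $E$ is the projection onto those $\sigma$ with some $\sigma^{\mathcal U_\alpha}\ne0$, and Frobenius reciprocity alone proves (2). ∎

Let $f\in C_c^\infty(\mathbf G'(F_S))$ be bi-$J$-invariant and of type $\tau$ on both sides. Then $R(f)E=\sum_\sigma R(f_\sigma\otimes e_\sigma)$. Here $f_\sigma$ is a test function at $S$ and $p$, and $e_\sigma=\dim\sigma\cdot\overline{\operatorname{tr}\sigma}$ is a function on the compact group at the other places.

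With $h_\sigma=f_\sigma*f_\sigma^*$,
$$\|1_LR(f)E\|_{HS}^2=\int_{\ell(x)\le L}\ \sum_{\delta\in\mathbf G(\mathbb Q)}\sum_\sigma(h_\sigma\otimes e_\sigma)(x^{-1}\delta x)\,dx. \tag{6.1}$$
Fix a compact set of representatives $x$. Then only finitely many $\delta$ contribute, depending only on $L$ and the supports. The Plancherel theorem gives
$$|h_\sigma|\le\|f\|_2^2\ \text{ always},\qquad|h_\sigma|\le\varepsilon\|f\|_2^2\ \text{ if }|Z(\sigma)|\le B. \tag{6.2}$$
Write $\Pi$ for the orthogonal projection onto the cusp forms.

### Proof of Theorem B

Take $F=\mathbb Q$, $\mathfrak n=1$ and $B=|\Delta|$. Choose $S$ and $J$ so that one of the arithmetic quotients in $Y_1$ covers $\Gamma\backslash G$.

Choose an even Paley–Wiener function $\varphi$ that is positive and strictly decreasing on $[0,\infty)$. For example, take $\varphi(x)=\int_x^\infty y\psi(y)^2dy$, with $\psi\neq0$ real, even and Paley–Wiener. There is a radial $\gamma\in C_c^\infty(\mathfrak h)$ with $\hat\gamma(i\mu)=\varphi(|\mu|)$. Let $R(k_t)$ have symbol $\hat\gamma(\lambda/t)$. Then $k_t$ is supported in $|g|\ll1/t$, and $\|k_t\|_2^2\ll t^d$.

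Apply (6.1) to $f=k_t\otimes e_J$. By (6.2), central $\delta$ contribute $O(\varepsilon t^d)$. A non-central $\delta$ acts nontrivially on $X$, so $g=(x^{-1}\delta x)_\infty\notin K$ for almost every $x$. We show that the integrand is then $o(t^d)$.

Use Plancherel inversion. The tempered series other than the minimal principal series contribute $O(t^{d-1})$. On a minimal principal series $\pi_\mu$, consider the trace of $\pi_\mu(g^{-1})$ compressed to the $\tau$-part. As a function of $\mu$, it is the Fourier transform of a finite measure on $\mathfrak a$. This measure is the image of a smooth density on $K$ under the Iwasawa projection of $kg^{-1}$.

That map is analytic and nonconstant on every component of $K$, so the measure has no atoms. By Wiener's lemma, the mean absolute value of its Fourier transform over large balls tends to zero. This gives $o(t^d)$.

Dominated convergence and Lemma 6.1(2) now give $\|1_LR(k_t)(1-\Pi)\|_{HS}^2=o(t^d)$, since $\varepsilon$ was arbitrary. The same estimate follows on compact subsets of $\Gamma\backslash G$.

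Because $\Gamma$ is torsion-free, the kernel of $R(k_t)R(k_t)^*$ equals $\|k_t\|_2^2$ on the diagonal over any fixed compact set, for large $t$. Exhaust $\Gamma\backslash G$ by compact sets and use the local Weyl law on $X$. We obtain
$$\liminf_{t\to\infty}t^{-d}\int\varphi(x/t)^2\,dN_{\rm cusp}(x)\ge C_W\int_0^\infty\varphi(x)^2\,d(x^d).$$

Let $M(x)$ be a subsequential limit of the monotone functions $t^{-d}N_{\rm cusp}(tx)$. Donnelly's bound [Do, Theorem 9.1] gives $M(x)\le C_Wx^d$ and justifies passing to the limit. Integrating by parts,
$$\int_0^\infty(-\varphi^2)'(x)\,\big(C_Wx^d-M(x)\big)\,dx\le0.$$
Since $(-\varphi^2)'>0$ almost everywhere, $M(x)=C_Wx^d$. This proves the cuspidal law, and Theorem A gives the law for $N_{\rm disc}$. ∎

## 7. Proof of Theorem C

It suffices to prove convergence along a subsequence of any given sequence of ideals with $N\mathfrak n\to\infty$. Give each $\sigma\in\widehat{\mathcal G}$ the probability $(\dim\sigma)^2/n$.

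**Lemma 7.1.** After passing to a subsequence, one of the following holds.

**(a)** A fixed $p$ as in §6 is prime to every $\mathfrak n$, and the mean of $|Z(\sigma)|$ is bounded.

**(b)** The probability that some $\sigma^{\mathcal U_\alpha}$ is nonzero tends to zero.

*Proof.* Suppose first that $\mathfrak n$ has boundedly many prime divisors. Some fixed $p$ then works along a subsequence. Fix $\alpha$ and omit it from the notation.

The number of eigenvalues of $z$ on $\sigma^{\mathcal U}$ is at most the number of irreducible representations $\sigma'$ of $\mathcal P/\mathcal U$ occurring there. Its mean is thus at most
$$\frac1{|\mathcal G|}\sum_{\sigma'}\ \sum_{\sigma\subset\mathrm{Ind}\,\sigma'}(\dim\sigma)^2\le\frac1{|\mathcal G|}\sum_{\sigma'}[\mathcal G:\mathcal P]^2(\dim\sigma')^2=\frac{|\mathcal G|}{|\mathcal P||\mathcal U|}.$$
This ratio is a product over the prime powers $\mathfrak p^k$ exactly dividing $\mathfrak n$. Each of the three local orders is comparable to $N\mathfrak p^{k\dim}$, uniformly in $\mathfrak p$ and $k$, where $\dim$ is the dimension of the corresponding $F$-group. Since $\dim\mathbf G'=\dim P+\dim U_P$, each local ratio is bounded. This proves (a).

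Otherwise we may assume that the number of prime divisors tends to infinity. The local factors of $\sigma$ are independent. It is therefore enough to show, for $q=N\mathfrak p$ large and every $k\ge1$, that the factor at $\mathfrak p^k$ has no $\mathcal U_\alpha$-fixed vector with probability bounded below.

For large $q$ we have good reduction. Choose an anisotropic maximal torus $\mathbb T$ over $\mathbb F_q$. It lies in no proper rational parabolic subgroup.

If $k=1$, the characters of $\mathbb T(\mathbb F_q)$ in general position give irreducible cuspidal Deligne–Lusztig representations [Ca, Chapters 7–9]. Their number is $\gg q^{\dim\mathbb T}$, and each has squared dimension $\asymp q^{\dim\mathbf G'-\dim\mathbb T}$. Their total probability is bounded below.

If $k\ge2$, the last congruence layer is $\mathfrak g(\mathbb F_q)$. Identify it with its dual by the Killing form. The restriction of $\sigma$ to this layer is supported on one adjoint orbit. The probability of an orbit is proportional to its size, as one sees by restricting the regular representation.

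If $\sigma$ has a $\mathcal U_\alpha$-fixed vector, its orbit meets $(\operatorname{Lie}U_{P_\alpha})^\perp=\operatorname{Lie}P_\alpha$. The orbits of regular elements of $\operatorname{Lie}\mathbb T$ do not meet this subalgebra, and they fill a proportion at least $1/|W|-o(1)$ of $\mathfrak g(\mathbb F_q)$. This proves (b). ∎

Given $\varepsilon>0$, choose $B$ so that $|Z(\sigma)|>B$ eventually has probability at most $\varepsilon$. In case (a) use Markov's inequality, and in case (b) take $B=0$. Let $E$ be given by Lemma 6.1.

**Step 1: compact sets.** We claim that
$$\limsup\ n^{-1}\|1_LR(f)E\|_{HS}^2\ll\varepsilon\|f\|_2^2, \tag{7.1}$$
with a constant independent of $L$ and $\varepsilon$. The central terms of (6.1) satisfy this bound by (6.2).

Fix a non-central $\delta$ and a point $x$ for which it contributes. Let $y\in\mathcal G$ be the image of $x^{-1}\delta x$. Cauchy–Schwarz and character orthogonality give
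$$n^{-1}\sum_\sigma\dim\sigma\,|\operatorname{tr}\sigma(y)|\le|\mathrm{class}(y)|^{-1/2}.$$

The size of this conjugacy class tends to infinity. To see this, take a divisor $\mathfrak p^k$ of $\mathfrak n$ whose norm tends to infinity. If $\mathfrak p$ is fixed, the class of a non-central element in $\mathbf K_{\mathfrak p}$ is infinite, so its finite images grow. If $N\mathfrak p\to\infty$, the reduction of $x^{-1}\delta x$ is eventually non-central, and its class has size $\gg N\mathfrak p$. Dominated convergence proves (7.1).

**Step 2: intermediate heights.** In Lemma 2.2, the coordinates of $\log u$ in an $F$-basis of root vectors now lie in $\mathfrak n$ times a fixed fractional ideal. That ideal has $O(Z^{[F:\mathbb Q]}/N\mathfrak n)$ nonzero elements with all conjugates at most $Z$. So the count in Lemma 2.2 is $1+O(e^{2\rho(H)}/N\mathfrak n)$.

For $k$ supported in a fixed compact set, $T\ge1$ and $-1\le L\le T$, we obtain
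$$\|(1_T-1_L)R(k)\|_{HS}^2\ll n\|k\|_2^2\big(e^{-c_3L}+T^r/N\mathfrak n\big) \tag{7.2}$$
with some $c_3>0$.

Note that $\log n\ll\log N\mathfrak n$. Let $V_\mu$ be the span of all eigenforms on $Y_{\mathfrak n}$ with $\mathrm{dist}(\operatorname{Im}\lambda,W\mu)\le1$. Then (4.1), (2.2) and (7.2) give, uniformly in $\mathfrak n$,
$$\dim V_\mu\ll n(2+|\mu|)^{d+1}. \tag{7.3}$$

The norm of $R(h)$ on $V_\mu$ decays faster than any power of $|\mu|$, uniformly in $\mathfrak n$. By (7.3), the normalized traces of $h$ are therefore uniformly approximated by those of $h*(k_\gamma\otimes e_J)$, as $\gamma$ runs through an approximate identity. By polarization it suffices to take $h=f*f^*$, with $f$ as in §6.

Write $\mathrm v$ for the adelic covolume. We must show that the squared Hilbert–Schmidt norm of $R(f)$ is $o(n)$ on the residual space and $n\mathrm v\|f\|_2^2+o(n)$ on the cuspidal space.

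**Step 3: residual forms.** By (7.3), it is enough to prove $\dim V_\mu^{\rm res}=o(n)$ for fixed $\mu$.

The operator $A_\mu E$ agrees with $A_\mu$ on $V_\mu^{\rm res}$. Its reach is at most some $s=s(\varepsilon)$, and $\|E\|\le1$. Take $T=C'\log N\mathfrak n$ with $C'$ large. Then (4.1), (7.1) and (7.2) give
$$\limsup\ n^{-1}\dim V_\mu^{\rm res}\ll_\mu\varepsilon+e^{2\kappa s}e^{-c_3L}.$$
Let $L\to\infty$ and then $\varepsilon\to0$.

**Step 4: cusp forms.** Split $\|R(f)\Pi\|_{HS}^2$ into three ranges of height.

*The range $\ell\le L$.* For large $\mathfrak n$, only $\delta=1$ contributes to the diagonal of the kernel of $R(f)R(f)^*$. Hence
$$\|1_LR(f)\|_{HS}^2=n\,\mathrm{vol}\{\ell\le L\}\,\|f\|_2^2 .$$
Since $1-\Pi=E(1-\Pi)$, estimate (7.1) shows that inserting $\Pi$ changes this by $o(n)$.

*The range $L<\ell\le T$.* The operator $R(f)$ is a finite sum of operators $R(k)$ composed with bounded Hecke operators. By (7.2), this range contributes $O(ne^{-c_3L})+o(n)$.

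*The range $\ell>T$.* Here some simple root satisfies $\alpha(H)\ge c_4T$, with $c_4>0$ fixed. Lemma 2.1, with $\kappa=0$, gives for every cusp form
$$\|(1-1_T)\phi\|_2\ll ne^{-c_4T}\|\nabla\phi\|_2 .$$
For large $C'$ the factor $ne^{-c_4T}$ tends to zero. By (7.3), $\|\nabla R(f)\Pi\|_{HS}^2=O(n)$. So this range contributes $o(n)$.

Letting $L\to\infty$ gives $n^{-1}\|R(f)\Pi\|_{HS}^2\to\mathrm v\|f\|_2^2$. This proves Theorem C. ∎

## References

- [ABB] M. Abert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet, *On the growth of $L^2$-invariants for sequences of lattices in Lie groups*, Ann. of Math. 185 (2017).
- [A1] J. Arthur, *A Paley–Wiener theorem for real reductive groups*, Acta Math. 150 (1983).
- [A2] J. Arthur, *An introduction to the trace formula*, Clay Math. Proc. 4 (2005).
- [Bo] A. Borel, *Introduction aux groupes arithmétiques*, Hermann, 1969.
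- [Bu] J. Bunce, *The joint spectrum of commuting nonnormal operators*, Proc. Amer. Math. Soc. 29 (1971).
- [Ca] R. Carter, *Finite groups of Lie type*, Wiley, 1985.
- [CH] K. Y. Chan, S. Huang, *Discrete series for the graded Hecke algebra of type $H_4$*, arXiv preprint, 2025.
- [CM] T. Colding, W. Minicozzi, *Harmonic functions on manifolds*, Ann. of Math. 146 (1997).
- [De] P. Delorme, *Formules limites et formules asymptotiques pour les multiplicités dans $L^2(G/\Gamma)$*, Duke Math. J. 53 (1986).
- [Do] H. Donnelly, *On the cuspidal spectrum for finite volume symmetric spaces*, J. Differential Geom. 17 (1982).
- [DW] D. DeGeorge, N. Wallach, *Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$*, I and II, Ann. of Math. 107 (1978) and 109 (1979).
- [FL1] T. Finis, E. Lapid, *On the remainder term of the Weyl law for congruence subgroups of Chevalley groups*, arXiv:1908.06626.
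- [FL2] T. Finis, E. Lapid, *An approximation principle for congruence subgroups II*, Math. Z. 289 (2018).
- [FL3] T. Finis, E. Lapid, *On the analytic properties of intertwining operators II*, arXiv:1705.08191.
- [FLM] T. Finis, E. Lapid, W. Müller, *Limit multiplicities for principal congruence subgroups of $GL(n)$ and $SL(n)$*, arXiv:1208.2257.
- [FM] T. Finis, J. Matz, *On the asymptotics of Hecke operators for reductive groups*, arXiv:1905.09078.
- [HC] Harish-Chandra, *Harmonic analysis on real reductive groups III*, Ann. of Math. 104 (1976).
- [Ji] L. Ji, *The Weyl upper bound on the discrete spectrum of locally symmetric spaces*, J. Differential Geom. 51 (1999).
- [La] R. Langlands, *On the functional equations satisfied by Eisenstein series*, Lecture Notes in Math. 544, 1976.
- [LP] P. Lax, R. Phillips, *Scattering theory for automorphic functions*, Princeton, 1976.
- [LV] E. Lindenstrauss, A. Venkatesh, *Existence and Weyl's law for spherical cusp forms*, Geom. Funct. Anal. 17 (2007).
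- [Ma] A. Maiti, *Weyl's law for arbitrary archimedean type*, arXiv preprint.
- [MW] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge, 1995.
- [M1] W. Müller, *The trace class conjecture in the theory of automorphic forms*, Ann. of Math. 130 (1989).
- [M2] W. Müller, *The Weyl law for congruence subgroups and arbitrary $K_\infty$-types*, arXiv:2302.02207.
- [Sa] P. Sarnak, *On cusp forms*, Contemp. Math. 53 (1986).
- [Sau] F. Sauvageot, *Principe de densité pour les groupes réductifs*, Compositio Math. 108 (1997).
- [Sav] G. Savin, *Limit multiplicities of cusp forms*, Invent. Math. 95 (1989).
- [Ta] Y. Takanashi, *A note on the Sauvageot density principle*, arXiv:2503.17958.
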